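# Universal conductance fluctuations and weak localization for random band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Landauer conductance of a random band matrix attached to two leads, in dimension $d\le3$. For a polynomial range of band widths, we prove that its fluctuations are asymptotically Gaussian, with the universal variance predicted by Altshuler and by Lee and Stone. For $d=1$ this variance is $2/(15\beta)$. We also prove Ohm's law, the bimodal law of transmission eigenvalues, and the weak localization corrections for $d=1,2$.

## 1. Introduction

### 1.1. The problem and previous results

Physics makes three basic predictions for a diffusive quantum conductor; see [Be].

* The conductance $g$ has a variance of order one, which depends only on the shape of the sample and on the symmetry index $\beta$ [Al, LS].
* Time-reversal symmetry lowers $\mathbb Eg$, by $1/3$ in a wire and by a logarithm of the size in two dimensions [AALR, GLK].
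* The transmission eigenvalues have density proportional to $1/(t\sqrt{1-t})$ [Do, Na].

Bachmann, Butz and De Roeck [BBD] posed the problem of deriving Ohm's law and the universal variance from a microscopic Hamiltonian. They proved Ohm's law for the DMPK ensemble, a model of wires in which isotropy of the transfer matrix is postulated. For $\beta=2$ they derived the DMPK conductance from an Anderson strip of fixed width, in a limit where both the disorder and the transverse hopping vanish.

Wang and Yao [WY] obtained the variance $1/15$ for an approximation to the $\beta=2$ DMPK ensemble. The strongest result is that of Wang and Wolfs [WW]. They expand the mean and variance for the $\beta=2$ DMPK ensemble itself, and obtain $1/15$ throughout its metallic regime. These variance results are quasi-one-dimensional and rely on determinantal structure.

For band matrices, delocalization and leading-order quantum diffusion are known for much narrower bands than ours [YY, ER, DYYY, LY]. Those results concern closed systems and do not give conductance fluctuations.

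### 1.2. The model

Fix $d\in\{1,2,3\}$, $\alpha>0$ and $E\in(-2,2)$. Let
$$\mathbb X=\mathbb Z\times(\mathbb Z/\lfloor\alpha L\rfloor\mathbb Z)^{d-1},\qquad \Lambda=\{x\in\mathbb X:1\le x_1\le L\}.$$
For an integer band width $W$, put $\ell=L/W$, $M=W^d$ and $N=|\Lambda|\asymp M\ell^d$.

Let $s$ be a probability distribution on $\mathbb Z^d\setminus\{0\}$, invariant under permutations and sign changes of the coordinates. For a fixed $c_0>0$, assume
$$c_0\mathbf 1(0<|x|\le c_0W)\le Ms(x)\le c_0^{-1}\mathbf 1(|x|\le W).$$
Put $s_{xy}=s(x-y)$ on $\mathbb X$, and $D=(2W^2)^{-1}\sum_xs(x)x_1^2\asymp1$.

The Hermitian matrix $H$ on $\Lambda$ has entries $H_{xy}=\sqrt{s_{xy}}A_{xy}$. The $A_{xy}$ are independent up to symmetry, $\mathbb E|A_{xy}|^2=1$, and each moment is uniformly bounded. Their laws are real and symmetric ($\beta=1$), or complex and rotation invariant ($\beta=2$).

Define diagonal matrices on $\Lambda$ by
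$$\gamma^{\rm l}_x=\sum_{y_1\le0}s_{xy},\qquad\gamma^{\rm r}_x=\sum_{y_1>L}s_{xy},\qquad\gamma=\gamma^{\rm l}+\gamma^{\rm r}.$$
Attach to each site $x$ a half-line with unit hopping, through a bond of strength $\sqrt{\gamma_x}$. Eliminating these leads gives the Green function
$$\mathcal G=(H-E-m\gamma)^{-1},\qquad m=-E/2+ib,\qquad b=\sqrt{1-E^2/4}.$$
Any kernel of $H-E-m\gamma$ lies in $\ker\gamma$ and is a reducing subspace; we invert on its orthogonal complement. The transmission matrix and the Landauer conductance are
$$\mathsf t=2ib\sqrt{\gamma^{\rm l}}\,\mathcal G\sqrt{\gamma^{\rm r}},\qquad T=\mathsf t^*\mathsf t,\qquad g=\operatorname{Tr}T.$$

Write $\nabla v=v_y-v_x$. Let $v$ equal $0$ to the left of $\Lambda$, equal $1$ to its right, and satisfy $\sum_ys_{xy}\nabla v=0$ on $\Lambda$. The classical conductance is $g_0=4b^2\sum_{\{x,y\}}s_{xy}(\nabla v)^2$. By Lemma 1 below,
$$g_0=(4-E^2)DW^2\alpha^{d-1}L^{d-2}\,(1+O(1/\ell)).$$
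Finally, let $\lambda_1\le\lambda_2\le\cdots$ list the numbers $\pi^2n^2+4\pi^2|q|^2/\alpha^2$, with $n\ge1$ and $q\in\mathbb Z^{d-1}$. Set $\zeta(k)=\sum_j\lambda_j^{-k}$.

### 1.3. The result

**Theorem.** Fix $\varepsilon>0$. Assume $W\le L^{1-\varepsilon}$, and
$$W\ge L^{5/6+\varepsilon}\quad(d=1),\qquad W\ge L^{2/3+\varepsilon}\quad(d=2,3).$$
There is $c>0$ such that the following hold as $L\to\infty$.

**(A) Universal conductance fluctuations.**
$$\operatorname{Var}g=\frac{12}{\beta}\zeta(2)+O(L^{-c}).$$
For $d=1$ the limit is $2/(15\beta)$. Moreover, any finite family of the variables $\operatorname{Tr}T^k-\mathbb E\operatorname{Tr}T^k$ converges, in law and in moments, to a centered Gaussian family. With $x=\arcsin\sqrt u$ and $x'=\arcsin\sqrt{u'}$, the limiting covariances $\Sigma_{jk}$ are given by
$$\sum_{j,k\ge1}\Sigma_{jk}\frac{u^ju'^k}{jk}=\frac2\beta\mathcal K(x,x'),$$
$$\mathcal K(x,x')=\sum_{k\ge2}\frac{\zeta(k)}k\Big[(x+x')^{2k}+(x-x')^{2k}-2x^{2k}-2x'^{2k}\Big].$$

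**(B) Weak localization.**
$$\mathbb Eg=g_0-\tfrac13\mathbf 1_{\beta=1}+O(L^{-c})\qquad(d=1),$$
$$\mathbb Eg=g_0-\mathbf 1_{\beta=1}\frac\alpha\pi\log\frac LW+O(1)\qquad(d=2).$$

**(C) Ohm's law and the bimodal law.** For each fixed $k\ge1$,
$$\frac{\mathbb E\operatorname{Tr}T^k}{g_0}=\int_0^1\frac{t^k\,dt}{2t\sqrt{1-t}}+O(L^{-c}).$$

To my knowledge, (A) is the first proof of universal conductance fluctuations in dimensions two and three. It is also the first for a microscopic diffusive Hamiltonian with $\beta=1$, and the first for such a Hamiltonian without iterated limits. I know of no earlier proof of the logarithmic correction in (B).

The predictions are expected to hold for narrower bands, down to $W\gg\sqrt L$ when $d=1$, and for the Anderson model. Those cases are not proved here.

### 1.4. Method

We use the idea by which Erdős and Knowles [EK] proved the Altshuler–Shklovskii formulas for the eigenvalue density, building on [FS, So]. One expands in nonbacktracking walks, discards complicated skeleton graphs, and sums the remaining ladders exactly.

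To apply it to transport, we encode $T$ in a determinant with a rotated boundary condition, following Nazarov [Na]. We expand this determinant by an Ihara–Bass formula with cavity weights, as in [JCC, WF]. For small real rotation angles, escape into the leads makes the expansion converge at the real energy $E$. Markov's polynomial inequality then recovers the Taylor coefficients, much as in [CGTV].

## 2. Preliminaries

Constants $C,c>0$ may change from line to line. Fix a sufficiently small $\delta>0$ and set
$$n_0=\lceil\ell^2M^\delta\rceil,\qquad\eta=M^{2\delta-1/2},\qquad\kappa=M^{3\delta-1}\ell^{(2-d)_+},\qquad r=1+\frac D{8\ell^2}.$$
For $d=1,2,3$, the hypothesis says that $M$ exceeds $\ell^5,\ell^4,\ell^6$, respectively, by a power of $L$. Hence
$$n_0\eta,\quad n_0^2\kappa,\quad Nn_0\kappa^2,\quad N\eta^3,\quad N\kappa\eta,\quad M^\delta\ell^{-1/2}\quad\text{are all }O(L^{-c}).\tag{1}$$

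An event is *overwhelming* if it fails with probability $O(L^{-K})$ for every $K$. A random variable $Z$ is *small* if $(\mathbb E|Z|^j)^{1/j}\le C_jL^{-c}$ for every $j$.

We may assume $|A_{xy}|^2\le M^\delta$. Indeed, write $A_{xy}$ as its modulus times an independent uniform sign or phase, and cap the squared modulus at $M^\delta$. Restore variance one by raising the squared modulus to $M^\delta$ with a suitable, superpolynomially small, independent probability. This leaves $H$ unchanged on an overwhelming event. That suffices, because $0\le T\le1$ by Lemma 4.

Let $S=(s_{xy})_{x,y\in\Lambda}$, and put
$$R=(1-S)^{-1},\qquad P=R^{1/2},\qquad\Gamma=SR,$$
$$\mathcal E(f)=\langle f,(1-S)f\rangle=\sum_x\gamma_x|f_x|^2+\tfrac12\sum_{x,y\in\Lambda}s_{xy}|\nabla f|^2.$$
Let $v^0_x$ be $x_1/L$ truncated to $[0,1]$, and let $\varphi_x=2-(x_1/L-1/2)^2$.

**Lemma 1.**

(a) $S\varphi\le(1-D\ell^{-2})\varphi$, $\ \|S\|\le1-D\ell^{-2}$, $\ \|R\|_{\infty\to\infty}\le C\ell^2$, and $R\gamma=1$.

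(b) $M\Gamma_{xy}$ is $O(\ell)$, $O(\log\ell)$, $O(1)$ for $d=1,2,3$. Also $(\Gamma^2)_{xx}\le C\ell^4/N$, $\ \operatorname{Tr}\Gamma\le C\ell^3$, and $\operatorname{Tr}S^2\le C\ell^d$.

(c) The operators $(m^{\pm2}-S)^{-1}$ are bounded by $C$ in both the Euclidean and the supremum norm.

(d) $|v-v^0|\le C/\ell$, $\ \mathcal E(v-v^0)\le CN\ell^{-3}$, and $g_0=4b^2DN\ell^{-2}(1+O(1/\ell))$.

*Proof.* (a) We have $\sum_{y\in\mathbb X}s_{xy}\varphi_y=\varphi_x-2D\ell^{-2}$, and $1\le\varphi\le2$ within distance $W$ of $\Lambda$. This gives the first three claims. The last is $(1-S)1=\gamma$.

(b) The law $s$ dominates a constant multiple of the uniform law on a punctured cube of side $\asymp W$. So on $[-\pi,\pi]^d$,
$$1-|\hat s(k)|\ge c\min(W^2|k|^2,1),\qquad1-\hat s(k)=DW^2|k|^2+O(W^4|k|^4).\tag{2}$$
Fourier inversion on $\mathbb X$, with Parseval's identity for $W|k|\ge1$, gives $s^{*n}\le CM^{-1}\min(n,\ell^2)^{-d/2}$. Apply this to half of the steps and (a) to the other half:
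$$(S^n)_{xy}\le CM^{-1}n^{-d/2}e^{-cn/\ell^2}.\tag{3}$$
Summing over $n$ proves (b).

(c) By (2), the spectrum of $S$ lies in $[-1+c,1]$, at positive distance from $z=m^{\pm2}$. Conjugation by $e^{\tau\operatorname{dist}(\cdot,x)/W}$ changes $S$ by $O(\tau)$ in norm, so the conjugated resolvent is bounded for small fixed $\tau$. Cauchy–Schwarz then gives $|(S(z-S)^{-1}f)_x|\le CM^{-1/2}M^{1/2}\|f\|_\infty$. Now use $z(z-S)^{-1}=1+S(z-S)^{-1}$.

(d) Linear functions are harmonic, so $|(1-S)(v-v^0)|\le C\gamma/\ell$. The first two claims follow from $R\gamma=1$ and $\sum\gamma_x\le CN/\ell$. The third follows from $\sum_{\{x,y\}}s_{xy}(\nabla v)^2=\sum_{\{x,y\}}s_{xy}(\nabla v^0)^2-\mathcal E(v-v^0)$. ∎

**Lemma 2.** Let $|U_{xy}|\le s_{xy}$ on $\Lambda$, and let $\varrho,\varrho'$ be the row and column sums of $U$. Then $\|U\|\le1$ and $\|U\|_{\rm HS}^2\le C\ell^d$. Each of $|\operatorname{Tr}UR|$, $\|UP\|_{\rm HS}^2$, $\|PU\|_{\rm HS}^2$ is at most $\operatorname{Tr}\Gamma$. Moreover:

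(a) If $|\varrho|+|\varrho'|\le C(\gamma+1/\ell)$, then $UP$ and $PU$ have norm $O(1)$ and Hilbert–Schmidt norm $O(\ell^{d/2})$.

(b) If $\|\varrho\|^2+\|\varrho'\|^2\le CN/\ell$, then $\|PUP\|_{\rm HS}\le C\ell^{3/2}$ and $|\operatorname{Tr}UR|\le C(\ell^d+\ell^{3/2})$.

*Proof.* The first claims follow by entrywise domination, since $R$ has nonnegative entries. From $(Uf)_x=\varrho_xf_x+\sum_yU_{xy}\nabla f$ we get
$$\|Uf\|^2\le2\|\varrho f\|^2+4\mathcal E(f).\tag{4}$$
Everything below applies equally to $U^*$.

In case (a), the right side of (4) is at most $C\mathcal E(f)$, so $\|UP\|\le C$. The Hilbert–Schmidt bound follows from $UP=U(1-S)^{1/2}+UPS$.

In case (b), apply (4) to the columns of $\Gamma$:
$$\|U\Gamma\|_{\rm HS}^2\le2\sum_x|\varrho_x|^2(\Gamma^2)_{xx}+4\operatorname{Tr}S\Gamma\le C\ell^3.$$
Since $R=1+\Gamma$, this gives $\|PUP\|_{\rm HS}^2\le\|UR\|_{\rm HS}\|U^*R\|_{\rm HS}\le C\ell^3$.

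For the trace, write $R=1+S+S^2R$. The first two terms contribute $O(\ell^d)$. Let $k_x$ be the $x$-th column of $PS$. Then
$$2(S^2R)_{xy}=\|k_x\|^2+\|k_y\|^2-\|k_x-k_y\|^2,$$
where $\|k_x\|^2=\Gamma_{xx}$ and $\sum_{x,y}s_{xy}\|k_x-k_y\|^2\le2\operatorname{Tr}S^2$. Conclude by Lemma 1(b) and $\sum_x(|\varrho_x|+|\varrho'_x|)\le CN\ell^{-1/2}$. ∎

**Lemma 3.** Put $\zeta_L(k)=\operatorname{Tr}(D\ell^{-2}\Gamma)^k$. Then $\zeta_L(k)=\zeta(k)+O(C^k\ell^{-c})$ for $k\ge2$. Also,
$$\zeta_L(1)=\tfrac16+O(\ell^{-c})\quad(d=1),\qquad\zeta_L(1)=\frac\alpha{2\pi}\log\ell+O(1)\quad(d=2).$$

*Proof.* Let $\Lambda'=\{1-W\le x_1\le L+W\}$ and $L'=L+2W+1$. Define $S'$ on $\Lambda'$ by extending a function through odd reflection at $x_1=-W$ and $x_1=L+W+1$, and then convolving with $s$. Its eigenfunctions are $\sin(\pi n(x_1+W)/L')e^{ik_\perp\cdot x_\perp}$, with eigenvalues $\hat s(\pi n/L',k_\perp)$. Its compression to $\Lambda$ is $S$.

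Let $e_j$ and $e'_j$ be the increasing eigenvalues of $1-S$ and $1-S'$. Interlacing and (2) give
$$e_j\ge e'_j\ge c\min(j^{2/d}\ell^{-2},1).$$
Let $j\le j_0=\ell^{1/10}$. A unit vector in the span of the first $j$ eigenfunctions has norm $O(j^{3/2}\ell^{-3/2})$ on $\Lambda'\setminus\Lambda$. Restrict this span to $\Lambda$. The min–max principle and (2) give
$$\ell\sqrt{e_j}=\sqrt{D\lambda_j}+O(\ell^{-1/3}).$$

The eigenvalues of $D\ell^{-2}\Gamma$ are $D\ell^{-2}(1-e_j)/e_j$. Their squares, summed over $j>j_0$, are $O(j_0^{1-4/d}+\ell^{-4}\operatorname{Tr}S^2)$. So this sequence is within $O(\ell^{-c})$ of $(1/\lambda_j)$ in Euclidean norm. This proves the claim for $k\ge2$.

For $d=1$, use $\operatorname{Tr}\Gamma=\operatorname{Tr}S^2R$. The terms $j>j_0$ then contribute $O(1/j_0+\ell^{-2}\operatorname{Tr}S^2)$ to $\zeta_L(1)$, and $\zeta(1)=1/6$.

For $d=2$, the terms $n>\ell^2$ contribute $O(\ell^2)$ to $\operatorname{Tr}\Gamma=\sum_{n\ge1}\operatorname{Tr}S^n$, by (3). For $n\le\ell^2$, Fourier inversion and (2) give
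$$s^{*n}(0)=(4\pi DW^2n)^{-1}\big(1+O(1/n+\sqrt n/\ell)\big).$$
A closed walk that leaves $\Lambda$ does so in one of its two halves. Apply Kolmogorov's maximal inequality to that half, and the bound on $s^{*n}$ to the other:
$$0\le s^{*n}(0)-(S^n)_{xx}\le\frac C{Mn}\min\Big(1,\frac{nW^2}{\operatorname{dist}(x,\Lambda^c)^2}\Big).$$
Summed over $x$ and $n\le\ell^2$, this is $O(\ell^2)$. Thus $\operatorname{Tr}\Gamma=N(2\pi DW^2)^{-1}\log\ell+O(\ell^2)$. ∎

## 3. The generating function and its Dyson equation

Write $\operatorname{tr}$ for the trace of a $2\times2$ matrix. Set
$$\mathsf j=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad Q^{\rm l}=\operatorname{diag}(m,\bar m),\qquad Q^{\rm r}=e^{\theta\mathsf j/2}Q^{\rm l}e^{-\theta\mathsf j/2},$$
$$Z_x=E+\gamma^{\rm l}_xQ^{\rm l}+\gamma^{\rm r}_xQ^{\rm r},\qquad K(\theta)=H\otimes1_2-\bigoplus_xZ_x.$$
Our generating function is
$$f(\theta)=\log\det\big(1-\sin^2(\theta/2)\,T\big).$$

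**Lemma 4.** We have $0\le T\le1$. If $K(0)$ is invertible, then $e^{f(\theta)}=\det K(\theta)/\det K(0)$.

*Proof.* Let $\mathsf r=1+2ib\sqrt{\gamma^{\rm r}}\,\mathcal G\sqrt{\gamma^{\rm r}}$. The identity $\mathcal G-\mathcal G^*=2ib\,\mathcal G^*\gamma\mathcal G$ gives $\mathsf r^*\mathsf r+T=1$.

With $\mathsf s=\sin(\theta/2)$ and $\mathsf c=\cos(\theta/2)$, we have $Q^{\rm r}-Q^{\rm l}=2ib\,\mathsf s\left(\begin{smallmatrix}-\mathsf s&\mathsf c\\\mathsf c&\mathsf s\end{smallmatrix}\right)$. Since $K(0)^{-1}=\mathcal G\oplus\mathcal G^*$,
$$\frac{\det K(\theta)}{\det K(0)}=\det\begin{pmatrix}\mathsf c^2+\mathsf s^2\mathsf r&\mathsf{sc}(1-\mathsf r)\\-\mathsf{sc}(1-\mathsf r^*)&\mathsf c^2+\mathsf s^2\mathsf r^*\end{pmatrix}=\det(\mathsf c^2+\mathsf s^2\mathsf r^*\mathsf r).$$
The last step uses that the two upper blocks commute. ∎

The Dyson equation for $K(\theta)$ is
$$-Q_x^{-1}=Z_x+\sum_{y\in\Lambda}s_{xy}Q_y.\tag{5}$$
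Write $m^+=m$ and $m^-=\bar m$. We seek a solution of the form
$$Q_x=e^{\vartheta_x\mathsf j/2}\operatorname{diag}(\mu_x^+,\mu_x^-)\,e^{-\vartheta_x\mathsf j/2},\qquad\mu_x^\pm=m^\pm(1+\rho_x^\pm).$$
Outside $\Lambda$ we put $\rho^\pm=0$ and $\vartheta=\theta v$.

Call a function on $\Lambda$ *negligible* if its squared Euclidean norm is $O(N\ell^{-5})$. Functions of size $O(\ell^{-4})$ are negligible. So are functions of size $O(\ell^{-2})$ supported within distance $W$ of $\Lambda^c$.

**Lemma 5.** Let $\theta_0$ be a small constant and $h=\theta_0/\ell$. For complex $|\theta|\le\theta_0$ there is such a solution, holomorphic in $\theta$. The function $\vartheta$ is odd in $\theta$, and $\rho^\pm$ is even and vanishes at $\theta=0$. For real $\theta$, $\vartheta$ is real and $\rho^-=\overline{\rho^+}$. Moreover:

(a) $|\nabla\vartheta|\le Ch$ whenever $s_{xy}>0$. On $\Lambda$, $|\rho^\pm|\le Ch^2$ and $|\sum_{y\in\mathbb X}s_{xy}\nabla\vartheta|\le Ch^3$. Here $C$ does not depend on $\theta_0$.

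(b) If $\vartheta'$ corresponds to $\theta'$, the following functions are negligible:
$$\sum_ys_{xy}\nabla\vartheta\,\nabla\vartheta'-2D\theta\theta'\ell^{-2},\qquad\rho^\pm_x-\tfrac12D\theta^2\ell^{-2}.$$

(c) The function $\mathcal F(\theta)=-\sum_x\log\det Q_x+\frac12\sum_{x,y\in\Lambda}s_{xy}\operatorname{tr}Q_xQ_y$ satisfies
$$\mathcal F(\theta)-\mathcal F(0)=-g_0\theta^2/4+O(|\theta|^4N\ell^{-4}).$$

*Proof.* Put $b_x=(\mu_x^+-\mu_x^-)/2i$ and $\vartheta=\theta v+\psi$. Write (5) in the frame that diagonalizes $Q_x$. Its off-diagonal and diagonal entries are equivalent to
$$(1-S)\psi=\sum_{y\in\mathbb X}s_{xy}\Big(\frac{b_y}b\sin\nabla\vartheta-\nabla\vartheta\Big),\tag{6}$$
$$(m^\mp-m^\pm S)\rho^\pm=\frac{m^\mp(\rho^\pm)^2}{1+\rho^\pm}\mp i\sum_{y\in\mathbb X}s_{xy}b_y(1-\cos\nabla\vartheta).\tag{7}$$

Invert the operators on the left using Lemma 1. Consider the resulting map on the unit ball of the norm $\max(\|\psi\|_\infty/h,\ \|\rho^\pm\|_\infty/(Ah^2))$. On this ball $|\nabla\vartheta|\le Ch$, by Lemma 1(d). The size and Lipschitz constant of the map are $O(A\theta_0^2)$ in the $\psi$ component, and $O(1/A+Ah^2)$ in the $\rho$ components.

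Take $A$ large and then $\theta_0$ small. The map is a contraction. This gives existence, holomorphy and (a). Uniqueness gives the symmetries.

(b) By (6) and Lemma 1(d), $\mathcal E(\vartheta-\theta v^0)\le CN\ell^{-3}$. Together with (a) and Cauchy–Schwarz, this proves the first claim. The right side of (7) is therefore $\mp ibD\theta^2\ell^{-2}$ plus a negligible function. So is the left side of (7) evaluated at the constant $D\theta^2/(2\ell^2)$. Apply Lemma 1(c).

(c) By (6), the current $I_{xy}=s_{xy}b_xb_y\sin\nabla\vartheta$ is antisymmetric and divergence-free on $\Lambda$. Differentiating (5) and then summing by parts gives
$$\mathcal F'(\theta)=-\sum_x\operatorname{tr}(Q_x\,\partial_\theta Z_x)=-2\sum_{x\in\Lambda,\ y_1>L}I_{xy}=-2\sum_{\{x,y\}}I_{xy}\nabla v.$$
The difference $I_{xy}-b^2s_{xy}\nabla\vartheta$ is $O(s_{xy}h^3)$ and vanishes to third order at $\theta=0$. By Schwarz's lemma it is $O(s_{xy}|\theta|^3\ell^{-3})$. Since $v$ is harmonic, $\sum_{\{x,y\}}s_{xy}\nabla\vartheta\,\nabla v=\theta g_0/(4b^2)$. Now integrate in $\theta$. ∎

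We take $\theta_0$ so small that $\|Q_x\|\le1+D/(32\ell^2)$ for real $\theta$.

For a closed walk $w=(x_1,\dots,x_n)$ in $\Lambda$, put
$$F_\theta(w)=\operatorname{tr}(Q_{x_1}\cdots Q_{x_n})-\operatorname{tr}(Q^{\rm l})^n.$$
This is even in $\theta$. It is invariant under reversal of $w$, because each $Q_x$ is symmetric. For real $\theta$ it is real, because $\overline{Q_x}=\mathsf jQ_x\mathsf j^{-1}$.

Define $\omega_{xy}$ by $1+\omega_{xy}=e^{\nabla\vartheta\,\mathsf j/2}\operatorname{diag}(1+\rho_y^+,1+\rho_y^-)$. With $x_0=x_n$,
$$\operatorname{tr}\prod_iQ_{x_i}=\operatorname{tr}\prod_i(1+\omega_{x_{i-1}x_i})Q^{\rm l}.\tag{8}$$
The off-diagonal and diagonal parts of $\omega$ are
$$\omega^{\rm o}=\tfrac12\nabla\vartheta\,\mathsf j+O(h^3),\qquad\omega^{\rm d}=\operatorname{diag}(\rho_y^+,\rho_y^-)-\tfrac18(\nabla\vartheta)^2+O(h^4).\tag{9}$$
Off-diagonal factors contribute to a trace only in pairs. Hence, also for complex $\theta$,
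$$F_\theta(w)=O(\ell^{-2})\qquad\text{if }|w|\le4.\tag{10}$$

## 4. Nonbacktracking walks

In this section, the law of $H$ is either the original one or the law conditional on the moduli $|H_{xy}|$. Let $\sigma_{xy}=\mathbb E|H_{xy}|^2$ under this law, and assume
$$\|\sigma-S\|\le\eta,\qquad\|(\sigma-S)\varphi\|_\infty\le\eta.\tag{11}$$
Then $p=r^2\sigma$ satisfies
$$\sum_y(p^n)_{xy}\le2,\qquad\sum_{n\ge1}(p^n)_{xy}\le\kappa.\tag{12}$$
The first bound holds because $p\varphi\le\varphi$. For the second, $\|p-S\|\le D/(2\ell^2)$ implies $\|p\|<1$ and $(1-p)^{-1}\le2R$ as quadratic forms. Let $p_x$ be the $x$-th column of $p$. Since $p_{xy}\le2M^\delta s_{xy}$,
$$\sum_{n\ge2}(p^n)_{xy}\le2\max_z\langle p_z,Rp_z\rangle\le8M^{2\delta}\max_z\Gamma_{zz},$$
and Lemma 1(b) applies.

An *edge* is a pair $\{x,y\}\subset\Lambda$ with $s_{xy}>0$. Closed walks are rooted and oriented. A walk is *nonbacktracking* if no step reverses the preceding one; for closed walks this is read cyclically.

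For a tuple $\mathbf w$ of walks, let $\mathsf G$ be the graph formed by the edges used, and let $j_e$ be the number of traversals of $e$. Call $\mathbf w$ *admissible* if $\mathsf G$ is connected and $j_e\ge2$ for all $e\in\mathsf G$. Its weight is
$$\operatorname{wt}(\mathbf w)=\prod_{e\in\mathsf G}p_e\,\eta^{j_e-2}.$$

**Lemma 6.**

(a) Consider admissible $k$-tuples of closed nonbacktracking walks of length at most $n_0$, for which $\mathsf G$ is not a cycle. Summing over them,
$$\sum_{\mathbf w}\frac{\operatorname{wt}(\mathbf w)}{|w_1|\cdots|w_k|}\le C_kNn_0\kappa^2.$$

(b) Consider admissible pairs of nonbacktracking walks of length at most $2n_0$ with a common starting point. Summing over them, $\sum\operatorname{wt}(\mathbf w)\le CNn_0^3$.

*Proof.* Constants may depend on $k$; in (b), $k=2$. Mark the vertices of $\mathsf G$ of degree at least three. In (b), also mark the at most three endpoints of the walks. All unmarked vertices have degree two. Suppressing them gives a multigraph, the *skeleton*, with $\nu$ vertices, $q\le Cn_0$ edges, and degrees $d_i$.

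Put $\chi=q-\nu$. Counting degrees gives $\chi\ge1$ and $\nu\le2\chi$ in (a). In (b) it gives $\chi\ge-1$ and $\nu\le2\chi+6$.

In (a), every walk visits a marked vertex. So for an upper bound we may drop the factors $1/|w_i|$ and require each walk to start at a marked vertex. In both cases the walks are then walks on the skeleton.

*Walks on a fixed $\mathsf G$.* Fix the starting points and the numbers of skeleton steps, with total $t\ge2q$. If vertex $i$ is visited $t_i$ times, counting endpoints, then $t_i\ge d_i$ and $\sum t_i=t+k$. Independent simple random walks on the skeleton follow any given admissible tuple with probability at least
$$\prod_id_i^{-t_i}\ge(2q)^{-(t+k-2q)}\prod_id_i^{-d_i}.$$
The reciprocal of the right side therefore bounds the number of tuples.

Each tuple has weight at most $\eta^{t-2q}\prod_{\mathsf G}p_e$. There are at most $\nu^k(t+1)^k$ choices of starting points and step numbers, and $2q\eta\le1/2$ by (1). Summing over $t$, the total weight on $\mathsf G$ is at most
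$$C^q\prod_id_i!\prod_{e\in\mathsf G}p_e.\tag{13}$$

*The sum over $\mathsf G$.* Label the marked vertices, and order the half-edges at each of them. Each $\mathsf G$ has $\nu!\prod d_i!$ distinct labellings, which cancels the factorials in (13). A labelled graph is determined by:

* its degree sequence, with at most $4^q$ choices;
* a pairing of the half-edges, with at most $(2q)^q$ choices;
* a path in $\Lambda$ for each skeleton edge.

Choose a spanning tree of the skeleton. By (12), each of the $\chi+1$ edges outside the tree contributes at most $\kappa$. For given lengths, the tree paths contribute at most $N2^{\nu-1}$. There are at most $(Cn_0)^{\nu-1}/(\nu-1)!$ choices of these lengths. The total for given $(\nu,q)$ is therefore at most
$$C^qN\frac{q^q\,n_0^{\nu-1}}{\nu!\,(\nu-1)!}\,\kappa^{\chi+1}\le C^qNq^{\chi-\nu}n_0^{\nu-1}\kappa^{\chi+1}\le C^qNn_0^{\max(\nu,\chi)-1}\kappa^{\chi+1},$$
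where we used $q^\nu/\nu!\le e^q$.

Summing over $\nu$ gives $C^\chi Nn_0^{2\chi-1}\kappa^{\chi+1}$ in (a), and $C^{\chi+2}Nn_0^{2\chi+5}\kappa^{\chi+1}$ in (b). Since $n_0^2\kappa\to0$, both series in $\chi$ are dominated by their first term. ∎

Let $H(w)$ be the product of $-H_{xy}$ over the steps of $w$. Let $F$ be a function on closed walks, invariant under change of root, with $|F(w)|\le Cr^{|w|}$. Set
$$Y[F]=-\sum_{w}\frac{H(w)F(w)}{|w|},$$
where $w$ runs over closed nonbacktracking walks of length at most $n_0$.

Below, $\sum^\circ$ runs over closed walks of length at least three with distinct vertices. We write $w^{-1}$ for the reversal of $w$, $w^2$ for $w$ traversed twice, and $\sigma(w)$ for the product of $\sigma_{xy}$ along $w$.

**Lemma 7.** Up to errors $O(L^{-c})$,
$$\mathbb EY[F]=-\frac{\mathbf 1_{\beta=1}}2\sum^\circ_{2|w|\le n_0}\frac{\sigma(w)F(w^2)}{|w|},$$
$$\operatorname{Cov}(Y[F],Y[F'])=\sum^\circ_{|w|\le n_0}\frac{\sigma(w)}{|w|}F(w)\big(F'(w^{-1})+\mathbf 1_{\beta=1}F'(w)\big).$$
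Joint cumulants of any fixed order $k\ge3$ are $O(L^{-c})$.

*Proof.* Expand each cumulant multilinearly. By independence and sign symmetry, the joint cumulant of $H(w_1),\dots,H(w_k)$ vanishes unless $\mathbf w$ is admissible. Since $r|H_e|\le\eta$, the moment–cumulant formula bounds it by $C_k\,r^{-\sum|w_i|}\operatorname{wt}(\mathbf w)$.

By Lemma 6(a) and (1), we may assume that $\mathsf G$ is a cycle. Each walk then winds around this cycle. Tuples with $j\ge3$ windings in total contribute at most
$$C_k\sum_n\operatorname{Tr}p^n\sum_{j\ge3}j^k\eta^{j-2}\le C_kN\kappa\eta.$$

Two cases remain. One walk may wind twice, which contributes only for $\beta=1$. Or two walks may each wind once, in opposite directions or, for $\beta=1$, in the same direction. Counting roots gives the formulas. ∎

## 5. Expansion of the determinant

**Proposition 8.** There is a deterministic even holomorphic function $e_1(\theta)=O(\ell^{d-2})$ on $|\theta|<\theta_0$ such that
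$$f(\theta)-\big(\mathcal F(\theta)-\mathcal F(0)+e_1(\theta)+Y[F_\theta]\big)$$
is small, uniformly for real $|\theta|<\theta_0$.

*Proof.* Fix a real $\theta$, and put
$$a_{xy}=|H_{xy}|^2,\qquad\xi_x=\sum_{y\in\Lambda}(a_{xy}-s_{xy})Q_y.$$

**Step 1: a good event.** On an overwhelming event depending only on $a$, condition (11) holds with $\sigma=a$, and for all $x$,
$$\|\xi_x\|\le\eta,\qquad\Big\|\sum_za_{xz}Q_z\xi_zQ_z\Big\|\le\eta^2.\tag{14}$$

To bound $\|a-S\|$ we use the matrix Bernstein inequality [Tr]. It states that independent centered Hermitian $N\times N$ matrices $X_i$ with $\|X_i\|\le a_*$ and $\|\sum\mathbb EX_i^2\|\le V_*$ satisfy
$$\mathbb P\Big(\big\|\sum X_i\big\|>t\Big)\le2N\exp\Big(-\frac{t^2}{2V_*+2a_*t/3}\Big).$$
We apply it with one summand per edge, so that $a_*=CM^{\delta-1}$ and $V_*=CM^{2\delta-1}$.

The other bounds follow from Hoeffding's inequality. For the second bound in (14), first condition on the edges at $x$. The terms involving only these edges total $O(Ma_*^2)$. The rest is a sum of $O(M^2)$ independent centered terms of size $O(a_*^2)$.

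Steps 2–5 take place on this event.

**Step 2: cavity weights.** We find matrices $G_{xy}=Q_x+c_{xy}$, indexed by directed edges, such that $\|c_{xy}\|\le3\eta$ and
$$G_{xy}^{-1}=-Z_x-\sum_{z\ne y}a_{xz}G_{zx}.\tag{15}$$
Put $u_x=\xi_x+\sum_za_{xz}c_{zx}$. By (5), the right side of (15) is $Q_x^{-1}-u_x+a_{xy}G_{yx}$. Thus (15) reads
$$c_{xy}=Q_xu_xQ_x+\mathcal R_{xy}(c).\tag{16}$$
On the ball $\|c\|_\infty\le3\eta$, the remainder $\mathcal R$ is $O(\eta^2)$ and has Lipschitz constant $O(\eta)$.

Let $(\mathcal Lc)_{xy}=Q_x\sum_za_{xz}c_{zx}Q_x$ and $c^0_{xy}=Q_x\xi_xQ_x$. By (12), $\|\mathcal L^n\|\le2(\max_x\|Q_x\|/r)^{2n}$, so $\|(1-\mathcal L)^{-1}\|\le C\ell^2$. By (14), $\mathcal Lc^0=O(\eta^2)$. Equation (16) becomes
$$c-c^0=(1-\mathcal L)^{-1}\big(\mathcal Lc^0+\mathcal R(c)\big).$$
Since $\ell^2\eta\to0$, this is a contraction on $\|c-c^0\|_\infty\le\eta$. Its solution satisfies $\|G_{xy}\|\le1+D/(16\ell^2)$.

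**Step 3: the Ihara–Bass identity.** Let $G_x=(Q_x^{-1}-u_x)^{-1}$ and $\mathsf w_{xy}=-H_{xy}G_{yx}$. Define a block matrix $B$ on directed edges whose only nonzero blocks are $B_{(x,y),(y,z)}=\mathsf w_{xy}$ for $z\ne x$. We claim that
$$\det(1-B)=\det K\,\prod_x\det G_x\prod_{\{x,y\}}\det(1-a_{xy}G_{xy}G_{yx}).\tag{17}$$

Write $B=\mathsf w(\mathsf{AD}-\mathsf J)$, where $(\mathsf A\phi)_{xy}=\phi_y$, $(\mathsf D\psi)_x=\sum_y\psi_{xy}$, and $\mathsf J$ reverses edges. Then
$$\det(1-B)=\det(1+\mathsf{wJ})\,\det\big(1-\mathsf D(1+\mathsf{wJ})^{-1}\mathsf{wA}\big).$$
The first factor is the product over edges in (17).

By (15), $G_y=(1-a_{xy}G_{yx}G_{xy})^{-1}G_{yx}$, and hence $G_yG_{xy}=G_{yx}G_x$. Inverting $1+\mathsf{wJ}$ edge by edge gives
$$\big((1+\mathsf{wJ})^{-1}\mathsf{wA}\phi\big)_{xy}=-H_{xy}G_y\phi_y-a_{xy}G_{yx}G_x\phi_x.$$
Since $G_x^{-1}+\sum_ya_{xy}G_{yx}=-Z_x$, the matrix in the second factor is $K\bigoplus_xG_x$. This proves (17).

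**Step 4: the local factors.** Taylor expansion gives, up to $O(N\eta^3)$,
$$-\sum_x\log\det G_x=-\sum_x\Big(\log\det Q_x+\operatorname{tr}Q_xu_x+\tfrac12\operatorname{tr}(Q_xu_x)^2\Big),$$
$$-\sum_{\{x,y\}}\log\det(1-a_{xy}G_{xy}G_{yx})=\sum_{\{x,y\}}\Big(a_{xy}\operatorname{tr}G_{xy}G_{yx}+\tfrac12a_{xy}^2\operatorname{tr}(Q_xQ_y)^2\Big).$$
In the second line, the part linear in $c$ is $\sum_x\operatorname{tr}Q_x(u_x-\xi_x)$. By (16), the part quadratic in $c$ is $\frac12\sum_x\operatorname{tr}Q_xu_xQ_x(u_x-\xi_x)+O(N\eta^3)$. So the quadratic terms of the two lines add up to $-\frac12\sum_x\operatorname{tr}Q_xu_xQ_x\xi_x$.

Here we may replace $u_x$ by $\xi_x$. Indeed, (16) and (14) give
$$\sum_{x,z}a_{xz}\operatorname{tr}(Q_x\xi_xQ_xc_{zx})=\sum_z\operatorname{tr}\Big[\Big(\sum_xa_{zx}Q_x\xi_xQ_x\Big)Q_zu_zQ_z\Big]+O(N\eta^3)=O(N\eta^3).$$
Therefore
$$\log|\det K|=\log|\det(1-B)|+\mathcal F(\theta)+\mathcal J(\theta)+O(N\eta^3),\tag{18}$$
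where
$$\mathcal J=\sum_{\{x,y\}}\Big((s_{xy}-a_{xy})\operatorname{tr}Q_xQ_y+\tfrac12a_{xy}^2\operatorname{tr}(Q_xQ_y)^2\Big)-\tfrac12\sum_x\operatorname{tr}(Q_x\xi_x)^2.$$

**Step 5: the nonbacktracking factor.** Condition on $a$, so that the $G_{xy}$ are deterministic. Expanding $\|B^n\|_{\rm HS}^2$ gives pairs of nonbacktracking walks of length $n$ with a common start. There are $O(M)$ choices for the final, unweighted edge. By Lemma 6(b), for $n\le2n_0$,
$$\mathbb E\big(\|B^n\|_{\rm HS}^2\mid a\big)\le CMNn_0^3\big(\max\|G_{xy}\|/r\big)^{2n}\le L^Ce^{-cn/\ell^2}.$$
So, overwhelmingly, $\|B^n\|\le\exp(-M^{\delta/2})$ for all $n\in[n_0,2n_0]$. Every larger power of $B$ is a product of such powers. Hence $1-B$ and $K$ are invertible, and
$$\log|\det(1-B)|=-\operatorname{Re}\sum_{n\le n_0}\frac{\operatorname{Tr}B^n}n+O(1/L)=\operatorname{Re}Y[F^G]+O(1/L),$$
where $F^G(w)=\operatorname{tr}\prod_iG_{x_ix_{i-1}}$.

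Let $F^Q(w)=\operatorname{tr}\prod_iQ_{x_i}$ and $F=F^G-F^Q$. Then $|F(w)|\le C\min(1,\eta|w|)\,r^{|w|}$. Taking the real part of $Y[F]$ replaces $F(w)$ by $\frac12(F(w)+\overline{F(w^{-1})})$, which obeys the same bound.

By Lemma 7, the conditional mean and variance of $\operatorname{Re}Y[F]$ are $O(\eta\sum_n\operatorname{Tr}p^n+L^{-c})=O(L^{-c})$. Its higher conditional cumulants are $O(L^{-c})$ too. So we may replace $\operatorname{Re}Y[F^G]$ by the real variable $Y[F^Q]$, with a small error.

**Step 6: subtraction.** Subtract (18) at $\theta=0$, and apply Lemma 4. Off the overwhelming events, $f$, $\mathcal J$ and $Y[F_\theta]$ still have polynomially bounded moments, the last by Lemma 7. So the exceptional events contribute a small error.

It remains to treat $\mathcal J(\theta)-\mathcal J(0)$. Expand $\xi_x$. Each trace becomes $F_\theta(w)$ with $|w|\le4$, which is $O(\ell^{-2})$ by (10). Let $e_1(\theta)$ be the mean. It is even and holomorphic, and
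$$|e_1(\theta)|\le C\ell^{-2}\sum_{x,y}\mathbb Ea_{xy}^2\le C\ell^{d-2}.$$

The centered part has two pieces. One is a sum of $O(NM)$ independent terms of size $O(a_*\ell^{-2})$. The other is a multilinear quadratic form in the variables $a_e-s_e$, with $O(NM^2)$ terms of size $O(a_*^2\ell^{-2})$. Khintchine's inequalities in degrees one and two bound every fixed moment norm by a constant times
$$\ell^{d/2-2}\big(M^\delta+M^{2\delta-1/2}\big).$$
This is $O(L^{-c})$ by (1), because $d\le3$. ∎

## 6. Summing the ladders

**Proposition 9.** For real $\theta,\theta'\in(-\theta_0,\theta_0)$,
$$\operatorname{Cov}(Y[F_\theta],Y[F_{\theta'}])=\frac2\beta\mathcal K(\theta/2,\theta'/2)+O(L^{-c}),$$
$$\mathbb EY[F_\theta]=\frac{\mathbf 1_{\beta=1}}2\sum_{k\ge1}\frac{\zeta_L(k)}k\theta^{2k}+e_2(\theta)+O(L^{-c}).$$
Here $e_2$ is even, holomorphic and $O(\ell^{d-2}+\ell^{-1/2})$ on the complex disc $|\theta|<\theta_0$.

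*Proof.* **Step 1: a transfer operator.** Apply Lemma 7 with $\sigma=S$, and extend its sums to all closed walks. This adds three kinds of terms.

* Walks beyond the length cutoff contribute $O(L^Ce^{-cM^\delta})$, since $\|Q_x\|/r\le e^{-c/\ell^2}$.
* Walks with a repeated vertex contribute $O(N\kappa^2)$. To see this, root the walk at that vertex and split it into two closed walks.
* Walks of length two contribute $O(\ell^{d-4})$ to the covariance, by (10). To the mean they contribute an even holomorphic function of size $O(\ell^{d-2})$, which we absorb in $e_2$.

On $\mathbb C^\Lambda\otimes\mathbb C^2\otimes\mathbb C^2$, let $\Omega=Q^{\rm l}\otimes Q^{\rm l}=\operatorname{diag}(m^2,1,1,\bar m^2)$ and
$$V_{xy}=s_{xy}(\omega_{xy}\otimes1+1\otimes\omega'_{xy}+\omega_{xy}\otimes\omega'_{xy}),\qquad\mathcal T=(S+V)\Omega.$$
Primes refer to $\theta'$. By (8), $\operatorname{Tr}\mathcal T^n$ is the sum of $\sigma(w)\operatorname{tr}(\prod Q)\operatorname{tr}(\prod Q')$ over closed walks of length $n$.

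Put $\mathcal P=(\Omega^{-1}-S)^{-1/2}$ and $X=\mathcal PV\mathcal P$. Call the components $+-$ and $-+$ *slow*; on them we take $\mathcal P=P$. Call the other two components *fast*; on them any choice of square root has $\|\mathcal P\|\le C$.

Step 2 shows that $\|X\|\le1/4$. It follows that
$$\sum_{n\ge1}\frac{\operatorname{Tr}\big(\mathcal T^n-(S\Omega)^n\big)}n=\sum_{k\ge1}\frac{\operatorname{Tr}X^k}k.$$
Indeed, replace $V$ by $tV$ with $0\le t\le1$. The blocks of $\mathcal T$ still have norm at most $p_{xy}$, so both series converge. Both are continuous logarithms of $1/\det(1-tX)$ that vanish at $t=0$.

Let $\Pi$ exchange the two factors $\mathbb C^2$, so that $\operatorname{tr}A^2=\operatorname{Tr}\Pi(A\otimes A)$. When $\theta'=\theta$, $\Pi$ commutes with all the operators above, and the last identity holds on each eigenspace of $\Pi$.

Write $\Delta\Phi=\Phi(\theta,\theta')-\Phi(\theta,0)-\Phi(0,\theta')$. Up to the errors listed above, we obtain
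$$\operatorname{Cov}=\frac2\beta\sum_{k\ge1}\frac{\Delta\operatorname{Tr}X^k}k,\qquad\mathbb EY[F_\theta]=-\frac{\mathbf 1_{\beta=1}}2\sum_{k\ge1}\frac{\operatorname{Tr}\Pi X(\theta,\theta)^k}k.\tag{19}$$

**Step 2: the blocks of $X$.** The remaining estimates hold for complex $\theta,\theta'$. Write $X=X_{\rm e}+X_{\rm o}$. Here $X_{\rm e}$ preserves the slow and fast subspaces, and $X_{\rm o}$ exchanges them. Split $V$ in the same way.

The part $V_{\rm o}$ consists of the terms with exactly one off-diagonal factor. By (9), its entries are $O(s_{xy}/\ell)$. By Lemma 5(a) and the antisymmetry of $\nabla\vartheta$, its row and column sums are $O(\gamma/\ell+\ell^{-3})$. Lemma 2(a) gives
$$\|X_{\rm o}\|\le C/\ell,\qquad\|X_{\rm o}\|_{\rm HS}^2\le C\ell^{d-2}.\tag{20}$$

The entries of $V_{\rm e}$ are $O(h^2s_{xy})$, so $\|X_{\rm e}\|\le C\theta_0^2$. The fast block of $X_{\rm e}$ has Hilbert–Schmidt norm $O(\ell^{d/2-2})$. Its trace is $O(\ell^{d-2})$. This is because, for $|U_{xy}|\le s_{xy}$ and $z=m^{\pm2}$, we have $\operatorname{Tr}U=0$ and hence
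$$|\operatorname{Tr}U(z-S)^{-1}|=|\operatorname{Tr}US(z-S)^{-1}|\le C\ell^d.\tag{21}$$

On the slow subspace, $\mathsf j\otimes\mathsf j$ acts as $-\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. By (9) and Lemma 5(b), the row and column sums of the slow block of $V_{\rm e}$ equal $D\ell^{-2}\Theta$ up to negligible functions, where
$$\Theta=\frac14\begin{pmatrix}\theta^2+\theta'^2&-2\theta\theta'\\-2\theta\theta'&\theta^2+\theta'^2\end{pmatrix}.$$

Let $X_*$ equal $D\ell^{-2}\Gamma\otimes\Theta$ on the slow subspace and zero on the fast one. Then $\|X_*\|_{\rm HS}\le C$. Apply Lemma 2(b) to each slow component of $\ell^2V_{\rm e}-DS\otimes\Theta$. This gives
$$\|X_{\rm e}-X_*\|_{\rm HS}\le C\ell^{-1/2},\qquad|\operatorname{Tr}\Pi(X_{\rm e}-X_*)|\le C(\ell^{d-2}+\ell^{-1/2}).\tag{22}$$
For small $\theta_0$ and large $L$, each of $X_{\rm e},X_{\rm o},X_*$ has norm at most $1/8$.

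**Step 3: the traces.** Expand $(X_{\rm e}+X_{\rm o})^k$. Only words with an even number of factors $X_{\rm o}$ have nonzero trace. For $k\ge3$, a word containing $X_{\rm o}$ has trace bounded by $C8^{-k}$ times
$$\|X_{\rm o}\|\,\|X_{\rm o}\|_{\rm HS}\|X_{\rm e}\|_{\rm HS}+\|X_{\rm o}\|^2\|X_{\rm o}\|_{\rm HS}^2\le C\ell^{-1/2}.$$
Together with (22), this gives, for $k\ge2$,
$$\operatorname{Tr}X^k=\operatorname{Tr}X_*^k+\mathbf 1_{k=2}\operatorname{Tr}X_{\rm o}^2+O(2^{-k}\ell^{-1/2}).\tag{23}$$
The same holds with $\Pi$ inserted in each trace.

The eigenvalues of $\Theta$ are $(\theta-\theta')^2/4$ on the symmetric vector and $(\theta+\theta')^2/4$ on the antisymmetric one. So $\operatorname{Tr}\Pi X_*^k=-\zeta_L(k)\theta^{2k}$ when $\theta'=\theta$. The second series in (19) is holomorphic in $\theta$. It is even, because conjugation by $\operatorname{diag}(1,-1)^{\otimes2}$ reverses the sign of $\theta$. Now (20), (22) and (23) prove the formula for the mean.

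For the covariance, we must show that $\operatorname{Tr}X$ and $\operatorname{Tr}X_{\rm o}^2$, which need not be small, cancel under $\Delta$. Note that $\Delta V_{xy}=s_{xy}\,\omega_{xy}\otimes\omega'_{xy}$.

Only $\omega^{\rm d}\otimes\omega'^{\rm d}=O(\ell^{-4})$ contributes to $\Delta\operatorname{Tr}X$. By Lemma 2 and (21),
$$|\Delta\operatorname{Tr}X|\le C\ell^{-4}(\operatorname{Tr}\Gamma+\ell^d)\le C/\ell.$$

Next, $\Delta V_{\rm o}$ has entries $O(\ell^{-3}s_{xy})$, so $\|\Delta X_{\rm o}\|_{\rm HS}\le C\ell^{-3/2}$ by Lemma 2. The product $X_{\rm o}(\theta,0)X_{\rm o}(0,\theta')$ flips both indices $\pm$, so its trace is zero. With (20), this gives $|\Delta\operatorname{Tr}X_{\rm o}^2|\le C/\ell$.

The covariance is therefore $\frac2\beta\sum_{k\ge2}\Delta\operatorname{Tr}X_*^k/k+O(L^{-c})$, where
$$\operatorname{Tr}X_*^k=\zeta_L(k)\,4^{-k}\big((\theta+\theta')^{2k}+(\theta-\theta')^{2k}\big).$$
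For small $\theta_0$, Lemma 3 completes the proof. ∎

## 7. Proof of the theorem

Put $u=\sin^2(\theta/2)$. There is a fixed $u_0\in(0,1/4)$ such that every even holomorphic function on $|\theta|<\theta_0$ is a holomorphic function of $u$ on $|u|\le2u_0$.

Let $n_1=\lceil\log^2L\rceil$. Markov's inequality states that a polynomial $\Phi$ of degree at most $n_1$ satisfies $\sup|\Phi'|\le(2n_1^2/u_0)\sup|\Phi|$ on $[0,u_0]$. Iterate it $k$ times, and apply the Hahn–Banach and Riesz theorems. We obtain a real measure $\nu_k$ on $[0,u_0]$, of total variation at most $C_kn_1^{2k}$, such that $\int\Phi\,d\nu_k$ is the coefficient $[u^k]\Phi$ for every such polynomial.

Now let $\Phi$ be holomorphic and bounded by $L^C$ on $|u|\le2u_0$. Truncating its Taylor series at degree $n_1$ changes it by at most $L^C2^{-n_1}$ on $[0,u_0]$. Hence, for every $K$,
$$\int\Phi\,d\nu_k=[u^k]\Phi+O(L^{-K}).\tag{24}$$

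Since $0\le T\le1$, this applies to $f=-\sum_ku^k\operatorname{Tr}T^k/k$ for every realization of $H$. Proposition 8 and Minkowski's inequality give
$$\operatorname{Tr}T^k-\mathbb E\operatorname{Tr}T^k=-k\int\big(Y[F_\theta]-\mathbb EY[F_\theta]\big)\,d\nu_k+\text{a small error}.$$
The logarithmic factors from $\nu_k$ are absorbed in $L^{-c}$.

**(A)** By Lemma 7, the joint cumulants of order at least three of these integrals tend to zero. By Proposition 9, and (24) in each variable, the covariances are $\Sigma_{jk}+O(L^{-c})$. This proves convergence in moments, and hence in law.

The coefficient of $uu'$ in $\mathcal K$ comes from the term $k=2$, and equals $6\zeta(2)$. So $\Sigma_{11}=12\zeta(2)/\beta$. For $d=1$, $\zeta(2)=\sum_n(\pi n)^{-4}=1/90$.

**(B)** By Lemma 5(c), Propositions 8 and 9, and (24),
$$\mathbb E\operatorname{Tr}T^k=-k\,[u^k]\Phi+O(L^{-c}).$$
Here $\Phi$ is even and holomorphic, and on the complex disc $|\theta|<\theta_0$,
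$$\Phi=-\frac{g_0\theta^2}4+\frac{\mathbf 1_{\beta=1}}2\sum_{j\ge1}\frac{\zeta_L(j)}j\theta^{2j}+O\big(|\theta|^4N\ell^{-4}\big)+O\big(\ell^{d-2}+\ell^{-1/2}\big).$$
Each error term is itself even and holomorphic, so Cauchy's estimate applies to it. The first has no term linear in $u$. Since $\theta^2=4u+O(u^2)$,
$$\mathbb Eg=g_0-2\cdot\mathbf 1_{\beta=1}\,\zeta_L(1)+O(\ell^{d-2}+L^{-c}).$$
Lemma 3 now gives (B).

**(C)** We have $g_0\asymp M\ell^{d-2}$ and $\zeta_L(1)\le C\ell$. So $\Phi/g_0=-\arcsin^2\sqrt u+O(L^{-c})$ on the disc. Finally,
$$k\,[u^k]\arcsin^2\sqrt u=\frac{4^k}{2k\binom{2k}k}=\int_0^1\frac{t^k\,dt}{2t\sqrt{1-t}}.$$
This proves (C). ∎
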